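\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Sd{{\mathbb S^d}}
\def\reals{{\mathbb R}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\cB{{\mathcal B}}
\def\cT{{\mathcal T}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\dist{\operatorname{dist}}
\def\SO{\operatorname{SO}}

\title{A Riesz-Sobolev Inequality for Spheres, and its Sharp Inverse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Riesz-Sobolev inequality on the sphere $\Sd$, $d\ge2$, in which all three functions are rearranged: two arbitrary functions on the sphere, and an arbitrary function on the rotation group. For indicator functions, near equality forces the sets to be close to two caps and a tube, with the optimal exponent. We also obtain the sharp inequality for three arbitrary subsets of $\SO(3)$ whose measures are near $\frac12$. The proofs rest on a maximum principle instead of symmetrization.
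\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and $G=\SO(d+1)$. Write $|\cdot|$ for the invariant probability measure on either $\Sd$ or $G$, and $\dist$ for geodesic distance on $\Sd$. The cap and the tube
\[
\cB(x,r)=\{y\in\Sd:\dist(x,y)<r\},\qquad
\cT(x,y,r)=\{R\in G:\dist(x,Ry)<r\}
\]
have the same measure $V(r)$. The \emph{radius} of a measurable set $E$ is $\rho(E)=V^{-1}(|E|)\in[0,\pi]$. Fix a pole $o$. Let $E^\star=\cB(o,\rho(E))$ if $E\subset\Sd$, and $E^\star=\cT(o,o,\rho(E))$ if $E\subset G$. For a nonnegative function put $f^\star=\int_0^\infty\one_{\{f>\lambda\}^\star}\,d\lambda$. For $f,g$ on $\Sd$ and $h$ on $G$, define
\[
h*g(x)=\int_G h(R)g(R^{-1}x)\,dR,\qquad \Lambda(f,g,h)=\langle h*g,f\rangle .
\]
We identify sets with their indicator functions, so that $\Lambda(A,B,C)=\int_C|A\cap RB|\,dR$.

In Euclidean space, Riesz \cite{riesz} and Sobolev \cite{sobolev} showed that $\langle h*g,f\rangle$ does not decrease when all three functions are rearranged. Burchard \cite{burchard} found the cases of equality. Christ began the study of near equality in \cite{christ1}, continued it in \cite{christ2,christ3}, and reached a quadratic stability estimate in \cite{christ4}. The three-function inequality also holds on the circle \cite{baernstein1}, and Christ and Iliopoulou \cite{ci} treated it, with its inverse theory, on compact connected Abelian groups.

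Less has been available on higher-dimensional spheres. The inequality of Baernstein and Taylor \cite{bt} rearranges two functions, while the third must already be a nonincreasing function of distance. O'Neill \cite{oneill} sharpened it in that setting. To find a form in which the kernel is also arbitrary, and is also rearranged, is an open problem recorded in \cite{cm}, with reference to \cite[\S8.11]{baernstein2}. Polarization needs a monotone kernel, and Steiner symmetrization needs a group of translations. We give such an inequality, together with its inverse theorem.

\begin{theorem}\label{thm:main}
For all nonnegative measurable functions $f,g$ on $\Sd$ and $h$ on $G$,
\[
\langle h*g,f\rangle\le\langle h^\star*g^\star,f^\star\rangle .
\]
\end{theorem}

Call $(r,s,t)$ \emph{strictly admissible} if these numbers are the sides of a nondegenerate spherical triangle, that is, if
\[
|r-s|<t<\min(r+s,\ 2\pi-r-s).
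\]

\begin{theorem}\label{thm:stable}
For each compact set $\mathcal K$ of strictly admissible triples there is $c_0=c_0(d,\mathcal K)>0$ such that the following holds. If $A,B\subset\Sd$ and $C\subset G$ have radii $(r,s,t)\in\mathcal K$, then
\[
\Lambda(A,B,C)\le\Lambda(A^\star,B^\star,C^\star)-c_0\,\delta^2,
\]
where
\[
\delta=\min_{x,y\in\Sd}\Big(|A\triangle\cB(x,r)|+|B\triangle\cB(y,s)|+|C\triangle\cT(x,y,t)|\Big).
\]
\end{theorem}

Some comments on these statements follow.
\begin{enumerate}
\item By duality, Theorem~\ref{thm:main} says that for \emph{every} convex function $\varphi$, caps maximize $\int_G\varphi(|A\cap RB|)\,dR$ among sets of given measures.
\item Take $h(R)=f_1(Ro)$, and let $g$ depend only on distance from $o$. Then $\Lambda=\iint f(x)f_1(y)g(\dist(x,y))\,dx\,dy$. Theorem~\ref{thm:main} therefore contains the Baernstein-Taylor inequality and removes its monotonicity hypothesis.
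\item Theorem~\ref{thm:stable} identifies all cases of equality for strictly admissible radii. Its exponent is optimal, as one sees by displacing the center of $A^\star$ alone. The constant $c_0$ comes from a compactness argument and is not effective.
\end{enumerate}

As in Euclidean space, a Brunn-Minkowski inequality is a consequence.

\begin{corollary}\label{cor:BM}
For nonempty compact sets $A,B\subset\Sd$ and $C\subset G$,
\begin{align*}
\rho(CB)&\ge\min(\pi,\ \rho(C)+\rho(B)),\\
\rho(\{R:A\cap RB\ne\emptyset\})&\ge\min(\pi,\ \rho(A)+\rho(B)).
\end{align*}
Consequently $\rho(C_1C_2)\ge\min(\pi,\rho(C_1)+\rho(C_2))$ for nonempty compact $C_1,C_2\subset G$, provided that one of them is invariant, on one side, under the stabilizer of a point.
\end{corollary}

For $d=2$ and $C_1=C_2=C$ with $|C|\le\frac12$, the last inequality reads $|C^2|\ge4|C|(1-|C|)$. Without the invariance hypothesis this is the strong Breuillard-Green conjecture of Jing, Tran and Zhang \cite{jtz}. They proved its asymptotic form as $|C|\to0$, and Machado \cite{machado} extended that result to all compact connected Lie groups. The conjecture would follow from a Riesz-Sobolev inequality for three arbitrary subsets of $\SO(3)$. We prove such an inequality, but only for a restricted range of measures; the conjecture itself is not settled here.

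Let $\Theta_d(a,b,c)=\Lambda(A^\star,B^\star,C^\star)$, where $(|A|,|B|,|C|)=(a,b,c)$.

\begin{theorem}\label{thm:group}
There is an absolute constant $\eps_0>0$ with this property. Let $\Gamma$ be a compact connected semisimple Lie group, and let $A,B,C\subset\Gamma$ have Haar probability measures within $\eps_0$ of $\frac12$. Then
\[
\langle\one_C*\one_B,\one_A\rangle\le\Theta_2(|A|,|B|,|C|).
\]
\end{theorem}

Tubes give equality in $\SO(3)$, and hence in every group that has $\SO(3)$ as a quotient. For sets of measure $\frac12$ the bound is $\frac14-\frac1{4\pi}$, whereas the sharp bound on the circle is $\frac3{16}$.

The analysis has four steps. (i) With $h$ fixed, the maximum of $\Lambda$ is a function of $a=\int f$ and $b=\int g$. A second variation shows that it is a subsolution of a degenerate elliptic equation which $\Theta_d$ solves exactly. (ii) The maximum principle then gives Theorem~\ref{thm:main}. (iii) The strong maximum principle carries equality from one pair $(a,b)$ to pairs with $b\to0$, where the structure of $h$ can be read off. (iv) An expansion about the maximizers gives Theorem~\ref{thm:stable}.

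Deriving a differential inequality for an extremal profile from the second variation is an idea of Bavard and Pansu \cite{bp}; Milman and Neeman \cite{mn} used it with several volume parameters. Step (iv) follows the scheme of \cite{christ4}, which in turn descends from \cite{be}.

\section{On the functional for caps}

Let $K_y\subset G$ be the stabilizer of $y$, and let $\nu_{x,y}$ be the invariant probability measure on the coset $\{R:Ry=x\}$. For each $y$, Haar measure on $G$ equals $\int\nu_{x,y}\,dx$. Hence
\begin{equation}\label{eq:kernel}
\Lambda(f,g,h)=\iint f(x)g(y)k(x,y)\,dx\,dy,\qquad k(x,y)=\int h\,d\nu_{x,y}.
\end{equation}
The quantity $|\Lambda|$ is at most the product of the $L^1$ norms of any two arguments and the $L^\infty$ norm of the third. If one argument is constant, $\Lambda$ is the product of the three integrals.

Put $\theta(x)=\dist(x,o)$ and $\theta(R)=\theta(Ro)$, and call functions of $\theta$ \emph{zonal}. For zonal functions,
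\begin{equation}\label{eq:zonal}
\Lambda(f,g,h)=\iiint f(\dist(z_1,z_2))\,g(\dist(z_2,z_3))\,h(\dist(z_3,z_1))\,dz_1dz_2dz_3,
\end{equation}
as one sees by taking $(z_1,z_2,z_3)=(o,x,Ro)$. This expression is symmetric in $f,g,h$. In particular $\Theta=\Theta_d$ is symmetric.

Let $\omega$ be uniformly distributed on $\mathbb S^{d-1}$. For $\tau\in[-1,1]$ set
\[
p(\tau)=\mathbb P(\omega_1>\tau),\qquad
\ell(\tau)=\mathbb E\,\omega_1\one_{\omega_1>\tau},\qquad
\kappa(\tau)=\mathbb E(\omega_1-\tau)_+ .
\]
Then $\ell=\tau p+\kappa$, and $\ell(\tau)$ is a positive constant multiple of $(1-\tau^2)^{(d-1)/2}$. Write $S=V'$, a constant multiple of $\sin^{d-1}$.

\begin{lemma}\label{lem:theta}
Let $(a,b,c)=(V(r),V(s),V(t))\in(0,1)^3$. Let $\tau$ be the number
$(\cos t-\cos r\cos s)/(\sin r\sin s)$, truncated to $[-1,1]$, and let $\sigma=S(s)/S(r)$. Then $\Theta$ is $C^2$ in $(a,b)$, and
\[
\Theta_{ab}=p(\tau),\qquad \Theta_{aa}=-\sigma\ell(\tau),\qquad \Theta_{bb}=-\sigma^{-1}\ell(\tau).
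\]
Moreover $\Theta\ge abc$, with strict inequality if $|\tau|<1$. The condition $|\tau|<1$ is equivalent to strict admissibility.
\end{lemma}

\begin{proof}
Two arcs of lengths $r,s$ which leave one point at angle $\gamma$ have endpoints less than $t$ apart if and only if $\cos\gamma>\tau$, apart from the values $\gamma=0,\pi$. With \eqref{eq:zonal} this gives $\Theta_{ab}=p(\tau)$.

Next, $\Theta_a=u(r)$, where $u(\theta(x))=|\cB(x,s)\cap\cB(o,t)|$. Move $x$ away from $o$ at unit speed. The boundary point of $\cB(x,s)$ in direction $\omega$ has normal velocity $-\omega_1$, where $\omega_1$ is the component pointing toward $o$. It lies in $\cB(o,t)$ when $\omega_1>\tau$. Thus
\begin{equation}\label{eq:uprime}
u'(r)=-S(s)\ell(\tau).
\end{equation}
This gives $\Theta_{aa}$, and $\Theta_{bb}$ follows by symmetry. The lower bounds hold because $\Theta$ is concave in $a$, strictly so where $|\tau|<1$, and equals $abc$ at $a=0,1$.
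\end{proof}

\section{A maximum principle}

The first lemma will be used both for $G$ acting on $\Sd$ and for a group acting on itself. Let a compact connected Lie group $\Gamma$ act transitively by isometries on a Riemannian manifold $X$, and define $\Lambda$ as before, using probability measures. For $h:\Gamma\to[0,1]$ let
\[
M_h(a,b)=\sup\Big\{\Lambda(f,g,h):\ f,g:X\to[0,1],\ \textstyle\int f=a,\ \int g=b\Big\}.
\]
The supremum is attained, since the kernel in \eqref{eq:kernel} is bounded. The function $M_h$ is Lipschitz on $[0,1]^2$.

\begin{lemma}\label{lem:touch}
Let $\cD\subset[0,1]^2$ be compact. Let $\Phi$ be continuous on $\cD$ and $C^2$ in its interior. Suppose that $M_h\le\Phi$ on $\partial\cD$, but not on all of $\cD$. Then there are $\eps>0$, a smooth $\tilde h:\Gamma\to[0,1]$, and Lipschitz $f,g:X\to[0,1]$, with $(a,b)=(\int f,\int g)$ interior to $\cD$, such that:
\begin{enumerate}
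\item[(i)] $\Lambda(f,g,h)>\Phi(a,b)$.
\item[(ii)] $\eps f-\tilde h*g$ is constant on $\{0<f<1\}$, and $\eps g(y)-\int\tilde h(R)f(Ry)\,dR$ is constant on $\{0<g<1\}$.
\item[(iii)] If $\phi,\psi$ are bounded and vanish a.e.\ outside $\{0<f<1\}$ and $\{0<g<1\}$ respectively, then at $(a,b)$,
\[
2\Lambda(\phi,\psi,\tilde h)-\eps\|\phi\|_2^2-\eps\|\psi\|_2^2
\le\Phi_{aa}\big({\textstyle\int}\phi\big)^2+2\Phi_{ab}{\textstyle\int\phi\int\psi}+\Phi_{bb}\big({\textstyle\int}\psi\big)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $3\eps=\max_\cD(M_h-\Phi)$. Choose a smooth $\tilde h$ with values in $[0,1]$ and $\|h-\tilde h\|_1<\eps$. Consider
\[
J(f,g)=\Lambda(f,g,\tilde h)-\tfrac\eps2\big(\|f\|_2^2+\|g\|_2^2\big)-\Phi\big({\textstyle\int f,\int g}\big)
\]
on the pairs of $[0,1]$-valued functions whose integrals lie in $\cD$. This set is weakly compact in $L^2\times L^2$, and $J$ is weakly upper semicontinuous. So $J$ has a maximizer $(f,g)$, and $J(f,g)>\eps$. This gives (i), and therefore $(a,b)\notin\partial\cD$.

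The first variation gives
\[
f=\min\Big(1,\ \max\big(0,\ \eps^{-1}(\tilde h*g-\Phi_a(a,b))\big)\Big),
\]
and a corresponding formula for $g$. Since $\tilde h$ is smooth, $f$ and $g$ are Lipschitz, and (ii) holds. If $\phi,\psi$ are supported where $f,g$ are bounded away from $0$ and $1$, then (iii) says that the second derivative of $J(f+\lambda\phi,g+\lambda\psi)$ at $\lambda=0$ is nonpositive. The general case follows by dominated convergence.
\end{proof}

The gradient of a Lipschitz function vanishes a.e.\ on each of its level sets. Thus $|\nabla f|$ and $|\nabla g|$ are admissible in (iii).

We return to the sphere. Let $c=\int h$. Call $\Phi$ a \emph{barrier} on $\cD$ if $\Phi\ge abc$ on $\cD$, and if at each interior point $\Phi_{aa}<0$, $\Phi_{bb}<0$, and
\begin{equation}\label{eq:barrier}
(\Phi_{aa}\Phi_{bb})^{1/2}>\tau\Phi_{ab}+\kappa(\tau)\quad\text{for some }\tau\in[-1,1].
\end{equation}
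By Lemma~\ref{lem:theta}, the two sides of \eqref{eq:barrier} are equal for $\Phi=\Theta(\cdot,\cdot,c)$ and the value of $\tau$ defined there.

\begin{proposition}\label{prop:max}
If $\Phi$ is a barrier on $\cD$ and $M_h\le\Phi$ on $\partial\cD$, then $M_h\le\Phi$ on $\cD$.
\end{proposition}

\begin{proof}
Suppose not. Apply Lemma~\ref{lem:touch}, and let $\tau$ satisfy \eqref{eq:barrier} at $(a,b)$. Put
\begin{gather*}
P=\int|\nabla f|,\qquad Q=\int|\nabla g|,\qquad N=\Lambda(|\nabla f|,|\nabla g|,\tilde h),\\
m=\int_G\int_{\Sd}\tilde h(R)\,\nabla f(Ry)\cdot R\nabla g(y)\,dy\,dR .
\end{gather*}
Differentiate the two identities in (ii), and integrate them against $\nabla f$ and $\nabla g$ respectively. The result is
\[
\eps\|\nabla f\|_2^2=m=\eps\|\nabla g\|_2^2 .
\]
Apply (iii) to $(|\nabla f|,\tau|\nabla g|)$ and to $(0,\sqrt{1-\tau^2}\,|\nabla g|)$, and add:
\begin{equation}\label{eq:second}
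2\tau N-2m\le\Phi_{aa}P^2+2\tau\Phi_{ab}PQ+\Phi_{bb}Q^2 .
\end{equation}

Fix $x,y$, and let $\xi=\nabla f(x)$ and $\zeta=\nabla g(y)$. When $R$ has law $\nu_{x,y}$, the vector $R\zeta$ is uniformly distributed on the sphere of radius $|\zeta|$ in the tangent space at $x$. Since $0\le\tilde h\le1$,
\[
\int\tilde h(R)\big(\xi\cdot R\zeta-\tau|\xi||\zeta|\big)\,d\nu_{x,y}
\le\int\big(\xi\cdot R\zeta-\tau|\xi||\zeta|\big)_+\,d\nu_{x,y}
=\kappa(\tau)|\xi||\zeta| .
\]
Integration in $x,y$ gives $m-\tau N\le\kappa(\tau)PQ$. Together with \eqref{eq:second}, this yields
\begin{align*}
0&\le\Phi_{aa}P^2+2\big(\tau\Phi_{ab}+\kappa(\tau)\big)PQ+\Phi_{bb}Q^2\\
&\le-2PQ\Big((\Phi_{aa}\Phi_{bb})^{1/2}-\tau\Phi_{ab}-\kappa(\tau)\Big).
\end{align*}
Hence $PQ=0$, so $f$ or $g$ is constant. Then $\Lambda(f,g,h)=abc\le\Phi(a,b)$, contrary to (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
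Let $0\le h\le1$ and $0<c<1$. For every $\eta>0$, Lemma~\ref{lem:theta} shows that
\[
\Phi=\Theta(a,b,c)+\eta\big(a(1-a)+b(1-b)\big)
\]
is a barrier on $[0,1]^2$. On the boundary of the square, $M_h=abc\le\Phi$. Apply Proposition~\ref{prop:max} and let $\eta\to0$. We obtain
\begin{equation}\label{eq:RS}
\Lambda(f,g,h)\le\Theta\big({\textstyle\int f,\int g,\int h}\big)
\quad\text{whenever }0\le f,g,h\le1,
\end{equation}
the cases $c=0,1$ being trivial. Apply this to the superlevel sets of three general functions, and integrate over the levels.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BM}]
If one of the two given sets is null, keep just one of its points and the inequality is immediate. Assume then that the measures are positive. We have $\Lambda(CB,B,C)=|B||C|$. By Theorem~\ref{thm:main}, $(CB)^\star$ must contain $C^\star B^\star=\cB(o,\rho(C)+\rho(B))$ up to a null set. Likewise, for $C=\{R:A\cap RB\ne\emptyset\}$ we have $\Lambda(A,B,C)=|A||B|$, so $C^\star$ essentially contains $\cT(o,o,\rho(A)+\rho(B))$.

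If $C_2=C_2K_y$, then $|C_1C_2|=|C_1(C_2y)|$ and $|C_2y|=|C_2|$, so the first inequality applies. If $C_1=C_1K_y$, then $C_1C_2=\{R:C_1y\cap RC_2^{-1}y\ne\emptyset\}$ and $|C_2^{-1}y|\ge|C_2|$, so the second applies. The other two cases follow by inversion.
\end{proof}

\section{A preliminary inverse theorem}

\begin{proposition}\label{prop:equality}
Let $f,g,h$ take values in $[0,1]$ and have integrals $V(r),V(s),V(t)$, where $(r,s,t)$ is strictly admissible. If equality holds in \eqref{eq:RS}, then for some $x_0,y_0$ these functions are a.e.\ the indicators of $\cB(x_0,r)$, $\cB(y_0,s)$ and $\cT(x_0,y_0,t)$.
\end{proposition}

In the next two lemmas $h$ is as in the proposition, $c=V(t)$, and $\Theta=\Theta(\cdot,\cdot,c)$. Let $\Omega\subset(0,1)^2$ be the set where $|\tau|<1$. It is connected, being an open rectangle in the coordinates $(r,s)$.

\begin{lemma}\label{lem:hopf}
$M_h=\Theta$ on $\overline\Omega$.
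\end{lemma}

\begin{proof}
We use Hopf's argument. The set $Z=\{z\in\Omega:M_h(z)=\Theta(z)\}$ is nonempty and relatively closed. If $Z\ne\Omega$, some closed disk in $\Omega$, with center $z_1$ and radius $\varrho$, meets $Z$ in exactly one point $z_0$, which lies on its boundary. Let
\[
w(z)=e^{-\lambda|z-z_1|^2}-e^{-\lambda\varrho^2},\qquad
L=\sigma^{-1}\partial_a^2+2\tau\,\partial_a\partial_b+\sigma\,\partial_b^2 .
\]
The operator $L$ is elliptic in $\Omega$. For large $\lambda$ we therefore have $Lw>0$ on a small closed disk $\cD\subset\Omega$ centered at $z_0$.

Put $\Phi=\Theta-\eta w-\eta'$. By Lemma~\ref{lem:theta}, uniformly on $\cD$,
\[
(\Phi_{aa}\Phi_{bb})^{1/2}-\tau\Phi_{ab}-\kappa(\tau)=\tfrac12\eta Lw+O(\eta^2).
\]
Also $\Theta>abc$ on $\cD$. So $\Phi$ is a barrier for all small $\eta,\eta'>0$.

The function $\Theta-M_h$ is nonnegative, and it is positive on the compact set $\partial\cD\cap\{w\ge0\}$. Choosing first $\eta$ and then $\eta'$ small, we obtain $M_h\le\Phi$ on $\partial\cD$. Proposition~\ref{prop:max} gives $M_h(z_0)\le\Theta(z_0)-\eta'$, a contradiction.
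\end{proof}

\begin{lemma}\label{lem:tube}
$h$ is the indicator function of a tube.
\end{lemma}

\begin{proof}
\emph{Step 1: invariance.} Now let $s>0$ be a small parameter. The point $(V(s+t),V(s))$ belongs to $\overline\Omega$, and there $\Theta=cV(s)$. By Lemma~\ref{lem:hopf} there are $[0,1]$-valued $f_s,g_s$ with these integrals such that
\[
\iint(1-f_s(x))\,g_s(y)\,k(x,y)\,dx\,dy=0 .
\]
Let $A_s=\{f_s=1\}$, and let $Y_s$ be the essential support of $g_s$. Then $|A_s|\le V(s+t)$ and $|Y_s|\ge V(s)$.

The function $R\mapsto k(Ry,y)$ is the orthogonal projection $\Pi_yh$ of $h$ onto the right $K_y$-invariant functions. The map $y\mapsto k(\cdot,y)$ is continuous into $L^2$, by continuity of translation on $L^2(G)$. It follows that
\begin{equation}\label{eq:support}
k(\cdot,y)=0\ \text{ a.e.\ outside }A_s,\qquad\text{for every }y\in Y_s .
\end{equation}
Since $0\le k\le1$ and $\int k(x,y)\,dx=c$, for such $y$ we get
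\[
\int k(1-k)\,dx\le|A_s|-c\longrightarrow0\qquad(s\to0).
\]
So any limit $y$ of points of $Y_s$, as $s\to0$, satisfies $\|\Pi_yh\|_2^2=c\ge\|h\|_2^2$. This forces $h=\Pi_yh$ and $h=h^2$.

Fix one such limit $y_0$. Then $h(R)=\one_E(Ry_0)$ for a set $E\subset\Sd$ of measure $c$. The groups $K_y$ and $K_{y_0}$ generate $G$ unless $y=\pm y_0$, and $h$ is not constant. Hence $Y_s$ accumulates only at $\pm y_0$.

The same reasoning applied to $h(R^{-1})$ shows that $h$ is also left invariant under a stabilizer. After a rotation, $E$ is therefore zonal. Note that $k(x,y)$ is the mean of $\one_E$ over the sphere with center $x$ and radius $\dist(y,y_0)$.

\emph{Step 2: a perimeter bound.} Let $\varsigma=\max_{y\in Y_s}\dist(y,\{\pm y_0\})$, which tends to $0$. Pass to a sequence $s\to0$, and replace $(y_0,E)$ by $(-y_0,-E)$ if necessary, so that the maximum is attained near $y_0$. After passing to a further subsequence, one of two cases occurs.
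\begin{enumerate}
\item[(a)] $Y_s$ stays away from $-y_0$. Then $\varsigma\ge s$. Put $\mu=1$.
\item[(b)] $Y_s$ has points tending to $-y_0$. Then $2V(\varsigma)\ge V(s)$. Since $k(\cdot,\pm y_0)=\one_{\pm E}$ and $|A_s|\to c$, \eqref{eq:support} shows that $E=-E$ a.e. Put $\mu=2^{1/d}$.
\end{enumerate}
In both cases $s\le(\mu+o(1))\varsigma$.

Let $\cL\subset[0,\pi]$ be the essential support of $\one_E$, regarded as a function of $\theta$, and let $\cL^\varsigma$ be its open $\varsigma$-neighborhood. By \eqref{eq:support}, $A_s$ contains almost every $x$ with $\theta(x)\in\cL^\varsigma\cap(\varsigma,\pi-\varsigma)$. As $d\ge2$,
\[
\int_{\cL^\varsigma}S(\theta)\,d\theta\le V(t+s)+2V(\varsigma)\le c+\mu S(t)\varsigma+o(\varsigma).
\]
Hence $E=\{\theta\in\cL\}$ a.e. Considering any finite number of complementary intervals of $\cL$, we also get
\begin{equation}\label{eq:perimeter}
\sum_eS(e)\le\mu S(t),
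\end{equation}
where $e$ runs over the endpoints in $(0,\pi)$ of all these intervals. Such endpoints cannot accumulate in $(0,\pi)$, so they are all the boundary points of $\cL$ there.

\emph{Step 3: $E$ is a cap.} Let $e_1$ be the largest endpoint in $(0,\pi/2]$, or $0$ if there is none. Let $e_2$ be the smallest in $(\pi/2,\pi)$, or $\pi$ if there is none. Put
\[
v_1=V(e_1),\qquad v_2=1-V(e_2),\qquad c'=\min(c,1-c).
\]
The band $e_1<\theta<e_2$ lies in $E$ or in its complement, so $v_1+v_2\ge c'$. Also $v_1,v_2\le\frac12$. The function $I=S\circ V^{-1}$ vanishes at $0$, is symmetric about $\frac12$, and is strictly concave, since $I'(V(\theta))=(d-1)\cot\theta$. By \eqref{eq:perimeter},
\[
I(v_1)+I(v_2)\le\mu I(c').
\]
In case (a), strict concavity forces $\{v_1,v_2\}=\{0,c'\}$. Then \eqref{eq:perimeter} allows no further endpoint, and $E$ is a cap.

In case (b), $v_1=v_2\ge c'/2$, so $2I(c'/2)\le2^{1/d}I(c')$. This is impossible because $I(v)v^{-(d-1)/d}$ is strictly decreasing. Indeed, that monotonicity is equivalent to
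\[
d\cos\theta\int_0^\theta\sin^{d-1}\alpha\,d\alpha<\sin^d\theta=d\int_0^\theta\sin^{d-1}\alpha\cos\alpha\,d\alpha . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equality}]
After rotations we may assume that $h$ is the indicator of $\cT(o,o,t)$. Replacing $f,g$ by their zonal averages $\bar f,\bar g$ does not change $\Lambda$. By the symmetry of \eqref{eq:zonal}, Lemma~\ref{lem:tube} applies to $R\mapsto\bar f(Ro)$ and to $R\mapsto\bar g(Ro)$. A tube $\cT(x,y,\cdot)$ of measure strictly between $0$ and $1$ is invariant under $K_o$ on both sides only if $x,y\in\{\pm o\}$. So $\bar f,\bar g$ are indicators of caps centered at $\pm o$. An average of a $[0,1]$-valued function can be an indicator only if it equals that function, so $f=\bar f$ and $g=\bar g$.

If the two centers agree we are done, because $\cT(-o,-o,t)=\cT(o,o,t)$. Otherwise
\[
\Lambda=\int_{\cB(-o,r)}u(\theta(x))\,dx<\int_{\cB(o,r)}u(\theta(x))\,dx=\Theta,
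\]
since by \eqref{eq:uprime} $u$ is nonincreasing and $u'(r)<0$. This contradicts equality.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm:stable}}

Suppose that the theorem fails. Then there is a sequence of triples $(A,B,C)$ with $\delta>0$ and $\Theta-\Lambda(A,B,C)=o(\delta^2)$, whose radii $(r_1,r_2,r_3)$ converge in $\mathcal K$. We suppress the index of the sequence, and pass to subsequences freely.

\emph{Compactness.} If $g$ is orthogonal to the spherical harmonics of degree less than $n$, Schur's orthogonality relations give $\|h*g\|_2\le D_n^{-1/2}\|h\|_2\|g\|_2$. Here $D_n\to\infty$ is the dimension of the space of harmonics of degree $n$. So $\Lambda$ is weakly continuous on bounded subsets of $L^2\times L^2\times L^2$, and a weak limit of our triples gives equality in \eqref{eq:RS}. By Proposition~\ref{prop:equality} the limit consists of indicator functions of two caps and the matching tube. The convergence is therefore strong, and $\delta\to0$.

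After rotations, the minimum defining $\delta$ is attained at $x=y=o$. Put
\[
F_1=\one_A-\one_{A^\star},\qquad F_2=\one_B-\one_{B^\star},\qquad F_3=\one_C-\one_{C^\star}.
\]

\emph{Coordinates.} On the two spheres use polar coordinates $(\theta,y)$, with $y$ in $Y_1=Y_2=\mathbb S^{d-1}$. On $G$ write $R=UR_\theta U'$, where $R_\theta$ is rotation by $\theta$ in a fixed plane containing $o$, and $y=(U,U')\in Y_3=K_o\times K_o$. In each case the measure is $S(\theta)\,d\theta\,dy$. Let $\omega$ and $\omega'$ be the directions of $Ro$ and $R^{-1}o$ as seen from $o$. They depend only on $U$ and only on $U'$ respectively, so they are independent and uniform.

Let $S_i=S(r_i)$, and replace $\theta$ by the variable $v$ defined by $V(\theta)=V(r_i)+\delta S_iv$. Extended by zero, $F_i$ becomes a function on $\reals\times Y_i$ with
\[
|F_i|\le1,\qquad vF_i\ge0,\qquad\iint F_i\,dv\,dy=0 .
\]
Let $\tau_i$ be the cosine of the angle opposite to $r_i$ in the limiting triangle. By the law of sines, the limits of $S_1S_2\ell(\tau_3)$, $S_1S_3\ell(\tau_2)$ and $S_2S_3\ell(\tau_1)$ have a common value $m>0$.

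\emph{Expansion.} Expand $\delta^{-2}(\Lambda(A,B,C)-\Theta)$, which tends to $0$, in $F_1,F_2,F_3$. The term linear in $F_i$ is $\delta^{-2}$ times the integral of $F_i$ against a nonincreasing function of $\theta$. By \eqref{eq:uprime}, the derivative of that function at $r_i$ is $-m/S_i+o(1)$. Since $F_i$ has mean zero, the term equals
\[
-\iint w_i\,|v|\,|F_i|\,dv\,dy,
\]
where the weights $w_i$ have a uniform positive lower bound and tend to $m$ locally uniformly. The other four terms are $O(1)$. Hence $\iint|v||F_i|=O(1)$, and the part of $F_i$ in $|v|>N$ has $L^1$ norm $O(1/N)$.

Let $F_i^\infty$ be a weak-$*$ limit of $F_i$, and put $\phi_i(y)=\int F_i^\infty(v,y)\,dv$. Then $\int\phi_i=0$, and for a.e.\ $y$,
\begin{equation}\label{eq:bathtub}
\int|v|\,|F_i^\infty(v,y)|\,dv\ge\tfrac12\phi_i(y)^2 .
\end{equation}
Equality holds only if $F_i^\infty(v,y)=\operatorname{sgn}v$ for $v$ between $0$ and $\phi_i(y)$, and $F_i^\infty(v,y)=0$ elsewhere.

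The trilinear term tends to $0$. Indeed $\Theta_{abc}$ is bounded near the limiting triple, so the parts with $|v|\le N$ contribute $O(N^3\delta)$. The remaining parts contribute $O(1/N)$.

The kernel of $\Lambda(F_1,F_2,C^\star)$ tends to the constant $p(\tau_3)$, so this term also contributes $0$ in the limit. The kernels of $\Lambda(F_1,B^\star,F_3)$ and $\Lambda(A^\star,F_2,F_3)$ are the indicators of $\dist(x,Ro)<r_2$ and of $\dist(x,R^{-1}o)<r_1$. In the new coordinates they converge a.e.\ to the indicators of $y\cdot\omega>\tau_2$ and of $y\cdot\omega'>\tau_1$.

Let $\chi,\chi'$ be the conditional expectations of $\phi_3$ given $\omega$ and given $\omega'$, and define
\[
L_\tau\chi(y)=\ell(\tau)^{-1}\int_{y\cdot\omega>\tau}\chi(\omega)\,d\omega .
\]
Passing to the limit and dividing by $m$, we obtain
\begin{equation}\label{eq:limit}
\tfrac12\sum_{i=1}^3\|\phi_i\|_2^2\le\sum_{i=1}^3\iint|v||F_i^\infty|
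\le\langle\phi_1,L_{\tau_2}\chi\rangle+\langle\phi_2,L_{\tau_1}\chi'\rangle .
\end{equation}

\emph{Spectral analysis.} By independence, $\|\chi\|_2^2+\|\chi'\|_2^2\le\|\phi_3\|_2^2$, with equality only if $\phi_3=\chi+\chi'$. By the Funk-Hecke formula and the Gegenbauer differential equation, $L_\tau$ multiplies harmonics of degree $n\ge1$ on $\mathbb S^{d-1}$ by
\[
C^{d/2}_{n-1}(\tau)\big/C^{d/2}_{n-1}(1),
\]
where $C^{d/2}_{n-1}$ is the Gegenbauer polynomial. This ratio is $1$ for $n=1$. For $n\ge2$ and $|\tau|<1$ its modulus is less than $1$, because $C^{d/2}_{n-1}(\cos\gamma)$ is a combination of the functions $\cos((n-1-2j)\gamma)$, $0\le j\le n-1$, with positive coefficients.

The right side of \eqref{eq:limit} is consequently at most the left side, and equality holds throughout. So there are vectors $\xi,\xi'$ tangent at $o$ such that
\[
\phi_1=\xi\cdot y,\qquad\phi_2=\xi'\cdot y,\qquad\phi_3=\xi\cdot\omega+\xi'\cdot\omega',
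\]
and equality holds in \eqref{eq:bathtub}. Each $F_i^\infty$ then takes only the extreme values $0$ and $\operatorname{sgn}v$. With the tail bound, this implies $F_i\to F_i^\infty$ in $L^1(\reals\times Y_i)$.

Finally let $x_\delta=\exp_o(\delta\xi)$ and $y_\delta=\exp_o(\delta\xi')$. By the first variation of distance, the sets $\cB(x_\delta,r_1)$, $\cB(y_\delta,r_2)$, $\cT(x_\delta,y_\delta,r_3)$ are given by $\theta<r_i+\delta\phi_i+O(\delta^2)$. Their rescaled differences from $A^\star,B^\star,C^\star$ thus converge in $L^1$ to the same limits $F_i^\infty$. So they are within $o(\delta)$ of $A,B,C$. This contradicts the definition of $\delta$. \qed

\section{Proof of Theorem~\ref{thm:group}}

Now $\Gamma$ acts on $X=\Gamma$ by left multiplication, and $\Theta=\Theta_2$. The stabilizers are trivial, so the averaging in Proposition~\ref{prop:max} is not available. A dichotomy replaces it: either the functions descend to $\mathbb S^2$, or their gradients span at least three dimensions.

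\begin{lemma}\label{lem:groupmax}
Let $h:\Gamma\to[0,1]$ have integral $c$, and let $\cD,\Phi$ be as in the first two sentences of Lemma~\ref{lem:touch}. Suppose that $\Phi\ge\Theta(\cdot,\cdot,c)$ on $\cD$, and that $\Phi_{aa}<0$, $\Phi_{bb}<0$ and $\Phi_{aa}\Phi_{bb}>\frac1{12}$ in its interior. If $M_h\le\Phi$ on $\partial\cD$, then $M_h\le\Phi$ on $\cD$.
\end{lemma}

\begin{proof}
Otherwise apply Lemma~\ref{lem:touch}. A left invariant vector field $Z$ commutes with left convolution, so (ii) gives
\begin{equation}\label{eq:Z}
\eps\|Zf\|_2^2=\Lambda(Zf,Zg,\tilde h)=\eps\|Zg\|_2^2 .
\end{equation}
Let $H$ be the identity component of the closed group of right translations that fix $f$. By \eqref{eq:Z}, $H$ also fixes $g$.

Suppose that $\dim\Gamma/H\le2$. This manifold is orientable and has finite fundamental group, because $H$ is connected and $\pi_1(\Gamma)$ is finite. So it is a point or a $2$-sphere. In the latter case an invariant metric is round, and $\Gamma$ acts through a surjection onto $\SO(3)$. Average $h$ over the kernel of the action and use \eqref{eq:RS}. In either case $\Lambda(f,g,h)\le\Theta(a,b,c)$, contrary to (i).

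Hence there are $Z_1,Z_2,Z_3$ for which the functions $Z_if$ are linearly independent. Put
\[
\xi=(Z_if)_{i\le3},\qquad\zeta=(Z_ig)_{i\le3},\qquad P=\int|\xi|>0,\qquad Q=\int|\zeta|>0 .
\]
We use the normalization of Lewis \cite{lewis}. The function $T\mapsto\int|T\xi|$ is a norm on $3\times3$ matrices, so it has a minimum on $\operatorname{SL}(3,\reals)$. Change basis so that the minimum is at the identity. The first variation then gives $\int\xi_i\xi_j/|\xi|=\frac13P\delta_{ij}$. By Cauchy-Schwarz, $\int|\xi\cdot e|\le P|e|/\sqrt3$ for every $e\in\reals^3$.

Let $m=\eps\|\xi\|_2^2=\eps\|\zeta\|_2^2$. Since $\int\xi=0$, \eqref{eq:Z} yields
\[
m=\iint\big(\tilde h(xy^{-1})-\tfrac12\big)\,\xi(x)\cdot\zeta(y)\,dx\,dy\le PQ/\sqrt{12}.
\]
On the other hand, (iii) applied to $(|\xi|,0)$ and to $(0,|\zeta|)$ gives $m\ge|\Phi_{aa}|P^2$ and $m\ge|\Phi_{bb}|Q^2$. Thus $\Phi_{aa}\Phi_{bb}\le\frac1{12}$, a contradiction.
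\end{proof}

It remains to construct $\Phi$. Write $a=\frac12(1+x)$, $b=\frac12(1+y)$ and
\[
\Theta(a,b,\tfrac12)=\tfrac12ab+\tfrac18W(x,y).
\]
Let $\cD$ be the disk $x^2+y^2\le0.8$. Lemma~\ref{lem:theta}, with $W(\pm1,0)=0$, gives
\begin{gather*}
W(x,0)=W(0,x)=1-\tfrac2\pi\big(x\arcsin x+\sqrt{1-x^2}\big),\\
W_{xy}=\tfrac2\pi\arcsin\frac{xy}{\sqrt{(1-x^2)(1-y^2)}}\quad\text{on }\cD .
\end{gather*}
Put $W_0=W(0,0)=1-\frac2\pi$, and
\[
U=W_0-0.29(x^2+y^2)+0.06\,x^2y^2-0.012(x^4+y^4).
\]

\begin{lemma}\label{lem:U}
On $\cD$ we have $U_{xx}<0$, $U_{yy}<0$, $U_{xx}U_{yy}>\frac13$, and $U-W\ge0.0003(x^2+y^2)$. On $\partial\cD$ we have $U>(1-|x|)(1-|y|)$.
\end{lemma}

\begin{proof}
Let $q=|xy|\le0.4$. We have $-U_{xx}=0.58+0.144x^2-0.12y^2>0$, and symmetrically for $U_{yy}$. Since $x^4+y^4\le0.8(x^2+y^2)$,
\[
U_{xx}U_{yy}\ge0.3364+0.01392(x^2+y^2)-0.01728(x^4+y^4)\ge0.3364 .
\]

On $\partial\cD$,
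\[
U-(1-|x|)(1-|y|)=W_0-1.23968+0.084q^2-q+\sqrt{0.8+2q}.
\]
This is concave in $q\in[0,0.4]$. It exceeds $0.018$ at $q=0$ and $0.002$ at $q=0.4$.

For the remaining bound, note first that $W(x,0)\le W_0-x^2/\pi-x^4/(12\pi)$. On $\cD$ the argument of the arcsine in $W_{xy}$ has modulus at most $\frac23$, and $\frac2\pi\arcsin z\le0.7z$ for $0\le z\le\frac23$. Integrating,
\[
W(x,y)-W(x,0)-W(0,y)+W_0\le0.7\,q^2/D,
\]
where $D=(1+\sqrt{1-x^2})(1+\sqrt{1-y^2})$. Using $x^2+y^2\ge2q$ and $x^4+y^4\ge2q^2$, we get
\[
U-W\ge0.0003(x^2+y^2)+0.056\,q+0.089\,q^2-0.7\,q^2/D .
\]
Also $D\ge1+n+\sqrt{1.2+2n}$, where $n=\sqrt{0.2+q^2}$. If $q\le0.35$, then $D>2.89$ and $0.7/D<0.249$, while $0.056q+0.089q^2\ge0.249q^2$. If $0.35\le q\le0.4$, then $D>3.09$ and $0.7/D<0.229$, while $0.056q+0.089q^2\ge0.229q^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
For any $h:\Gamma\to[0,1]$ of integral $c$,
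\[
M_h\le\Psi:=\min(ab,\ bc,\ ca,\ 1-a-b-c+ab+bc+ca).
\]
The last entry comes from $\Lambda(1-f,1-g,1-h)\ge0$. When $c=\frac12$, $\Psi=\frac12ab+\frac18(1-|x|)(1-|y|)$.

Let $\Phi^0=\frac12ab+\frac18U$. By Lemma~\ref{lem:U}, $\Phi^0$ satisfies the differential inequalities of Lemma~\ref{lem:groupmax}, and $\Phi^0>\Psi$ on $\partial\cD$ when $c=\frac12$. Moreover $\Phi^0-\Theta(\cdot,\cdot,\frac12)$ vanishes with its gradient at the center of $\cD$, has positive definite Hessian there, and is positive elsewhere on $\cD$.

Given $(a_0,b_0,c)$ near $(\frac12,\frac12,\frac12)$, add an affine function to $\Phi^0$ so that the sum $\Phi$ agrees with $\Theta(\cdot,\cdot,c)$ to first order at $(a_0,b_0)$. As $(a_0,b_0,c)\to(\frac12,\frac12,\frac12)$, the affine function tends to zero, and $\Theta(\cdot,\cdot,c)$ converges in $C^2(\cD)$ by Lemma~\ref{lem:theta}. Hence there is $\eps_0>0$, independent of $\Gamma$, such that the following hold when $a_0,b_0,c$ are within $\eps_0$ of $\frac12$:
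\begin{itemize}
\item $\Phi>\Psi$ on $\partial\cD$;
\item $\Phi-\Theta(\cdot,\cdot,c)$ is convex on a fixed small disk containing $(a_0,b_0)$, and is positive on the rest of $\cD$.
\end{itemize}
Thus $\Phi\ge\Theta(\cdot,\cdot,c)$ on $\cD$. Lemma~\ref{lem:groupmax} gives
\[
M_h(a_0,b_0)\le\Phi(a_0,b_0)=\Theta(a_0,b_0,c).
\]
Take $h=\one_C$ and $(a_0,b_0)=(|A|,|B|)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{baernstein1} A. Baernstein II, \emph{Convolution and rearrangement on the circle}, Complex Variables Theory Appl. 12 (1989), 33--37.
\bibitem{baernstein2} A. Baernstein II, \emph{Symmetrization in Analysis}, Cambridge University Press, 2019.
\bibitem{bt} A. Baernstein II and B. A. Taylor, \emph{Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space}, Duke Math. J. 43 (1976), 245--268.
\bibitem{bp} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\reals^2$}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 479--490.
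\bibitem{be} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.
\bibitem{burchard} A. Burchard, \emph{Cases of equality in the Riesz rearrangement inequality}, Ann. of Math. 143 (1996), 499--527.
\bibitem{christ1} M. Christ, \emph{An approximate inverse Riesz-Sobolev inequality}, arXiv:1112.3715.
\bibitem{christ2} M. Christ, \emph{Near equality in the Riesz-Sobolev inequality}, arXiv:1309.5856.
\bibitem{christ3} M. Christ, \emph{Near equality in the Riesz-Sobolev inequality in higher dimensions}, arXiv:1506.00157.
\bibitem{christ4} M. Christ, \emph{A sharpened Riesz-Sobolev inequality}, arXiv:1706.02007.
\bibitem{ci} M. Christ and M. Iliopoulou, \emph{Inequalities of Riesz-Sobolev type for compact connected Abelian groups}, arXiv:1808.08368.
\bibitem{cm} G. Csat\'o and A. Mas, \emph{Strict rearrangement inequalities: nonexpansivity and periodic Gagliardo seminorms}, arXiv:2411.15308.
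\bibitem{jtz} Y. Jing, C.-M. Tran and R. Zhang, \emph{Measure doubling of small sets in $\SO(3,\reals)$}, arXiv:2304.09619.
\bibitem{lewis} D. R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978), 207--212.
\bibitem{machado} S. Machado, \emph{Minimal doubling for small subsets in compact Lie groups}, arXiv:2401.14062.
\bibitem{mn} E. Milman and J. Neeman, \emph{The Gaussian double-bubble and multi-bubble conjectures}, Ann. of Math. 195 (2022), 89--206.
\bibitem{oneill} K. O'Neill, \emph{A sharpened rearrangement inequality for convolution on the sphere}, arXiv:1810.06813.
\bibitem{riesz} F. Riesz, \emph{Sur une in\'egalit\'e int\'egrale}, J. London Math. Soc. 5 (1930), 162--168.
\bibitem{sobolev} S. L. Sobolev, \emph{On a theorem of functional analysis}, Mat. Sb. 4 (1938), 471--497.
\end{thebibliography}

\end{document}
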